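# Optimal-rate Gaussian approximation for high-dimensional nonstationary time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem over rectangles for nonstationary, nonlinear time series in $\mathbb R^p$ with error $n^{-1/2+1/q}\log^{3/2}(pn)\log n$. We assume $q$ moments and physical dependence coefficients with $\sum_k k\,\theta_q(k)<\infty$. The covariance matrix is unrestricted and may be singular. The power of $n$ is optimal for every $q\in(2,\infty]$, and is the same as for independent observations. The result follows from a Berry–Esseen bound for general functions of independent random variables. For the confidence surfaces of Dette and Wu, it improves the Gaussian approximation error from $(nb_n)^{-1/8}$ to $(nb_n)^{-1/2}$, up to logarithms.

## 1. Introduction and results

Throughout, $|x|$ is the maximum norm, $|x|_2$ is the Euclidean norm, and $\|U\|_q=(E|U|^q)^{1/q}$. For matrices we write $A[a,b]=a^\top Ab$, $A[a]=A[a,a]$ and $\langle A,B\rangle=\operatorname{tr}(A^\top B)$. The vector of ones is $\mathbf 1$. Constants $C$ are absolute unless stated otherwise. For a centered random vector $F\in\mathbb R^p$, put
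$$
\rho(F)=\sup_{R}\,|P(F\in R)-P(Z\in R)|,\qquad Z\sim N(0,\operatorname{Cov}F),
$$
where $R$ ranges over axis-parallel rectangles.

Simultaneous inference for time series rests on bounds for $\rho$. Dette and Wu [DW], for example, construct confidence surfaces for a functional time series by applying such a bound to an estimator evaluated on a fine grid. Neighbouring grid values are almost perfectly correlated, so the bound must allow nearly singular covariance matrices.

### 1.1 Previous results

The rates below omit logarithmic factors.

**Independent observations.** The theory began with [CCK13]. The rate for unrestricted covariance was improved to $n^{-1/4}$ in [CCKK22] and to $n^{-1/3}$ in [GZ]. The rate $n^{-1/2}$ was first obtained under nondegeneracy conditions; see [CCKo, FKLZ, AL]. In November 2026, Lopes and Masini [LM] and Chernozhukov, Chetverikov, Kato and Koike [CCKK26] removed those conditions. The latter paper also obtains the sharp rate $n^{-1/2+1/q}$ under $q$ moments.

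**Dependent observations.**

- For unrestricted covariance, the main results are those of Zhang and Wu [ZW], Zhang and Cheng [ZC], and Chang, Chen and Wu [CCW]. The rate in [ZC], which [DW] uses, is $n^{-1/8}$. The rates in [CCW] are at best $n^{-1/6}$.
- Inserting the new independent bounds into the usual blocking argument does not give $n^{-1/2}$. Blocks of length $\ell$ cost $\sqrt{\ell/n}$ and discarding the gaps costs $\ell^{-1/2}$, which balances at $n^{-1/4}$.
- Bong, Kuchibhotla and Rinaldo [BKR] obtain $n^{-1/2}$ for $m$-dependent vectors under eigenvalue lower bounds.
- Su and Sun [SS] obtain $n^{-1/2}$ for martingales with sparse correlations and deterministic predictable covariance. Fluctuations of that covariance of order $n^{-1/2}$ reduce their rate to $n^{-1/4}$.
- For scalar stationary sequences, Jirak [J16] obtains $n^{-1/2}$ when $\sum_k k^2\theta_3(k)<\infty$. This condition is weakened in [J20].

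To my knowledge, the optimal high-dimensional rate was not known under physical dependence, even with geometric decay.

### 1.2 New results

Let $(\varepsilon_i)_{i\in\mathbb Z}$ be independent, and let
$$
X_t=G_t(\varepsilon_t,\varepsilon_{t-1},\dots)\in\mathbb R^p,\qquad S_n=n^{-1/2}\sum_{t=1}^nX_t ,
$$
where $X_t$ is centered and in $L^q$. The measurable maps $G_t$ may vary arbitrarily with $t$ and $n$. Let $X_t^{(i)}$ be $X_t$ with $\varepsilon_i$ replaced by an independent copy. Following Wu [W], define
$$
\theta_q(k)=\max_{t}\|X_t-X_t^{(t-k)}\|_q,\qquad B_q=\sum_{k\ge0}(k+1)\,\theta_q(k).
$$
We also use the smaller quantity
$$
\bar B=\max_{j\le p}\sum_{k\ge0}\Big(\frac1n\sum_{t=1}^nE\big(X_{tj}-X_{tj}^{(t-k)}\big)^2\Big)^{1/2}\le B_q .
$$

**Theorem 1.** *Let $n\ge2$ and $q\in(2,\infty]$. If $\operatorname{Var}(S_{nj})\ge\sigma^2>0$ for every $j$, then*
$$
\rho(S_n)\le C\,\frac{\bar B\,B_q}{\sigma^2}\;n^{-1/2+1/q}\,\log^{3/2}(pn)\,\log n .
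$$
*In particular, if $Ee^{|X_{tj}|/K}\le2$ and $\|X_{tj}-X_{tj}^{(t-k)}\|_2\le K\chi^k$ for all $t,j,k$ and some $\chi\in(0,1)$, then*
$$
\rho(S_n)\le C_\chi\,(K/\sigma)^2\,n^{-1/2}\log^{9/2}(pn)\,\log n .
$$

The exponent $1/2-1/q$ cannot be improved, even for $p=2$ (Section 6.3). For $q=\infty$ the power $3/2$ of $\log p$ cannot be improved either, by the independent examples in [CCKo, Proposition 2.1].

Theorem 1 is a special case of a result that needs neither a time order nor a sum structure. Let $I$ be finite, let $(\varepsilon_i)_{i\in I}$ be independent, and let $F=F(\varepsilon)\in\mathbb R^p$ be centered. Put
$$
D_iF=F-E[F\mid\varepsilon_l,\ l\ne i].
$$
Choose any sets $i\in N_0(i)\subseteq N_1(i)\subseteq\dots\subseteq N_{k_*}(i)=I$, and define
$$
D_{i,k}=E[D_iF\mid\varepsilon_l,\ l\in N_k(i)],\qquad D_{i,-1}=0,
$$
$$
e_k=\Big(\sum_i\|D_{i,k}-D_{i,k-1}\|_q^q\Big)^{1/q},\qquad m_k=\max_l\#\{i:l\in N_k(i)\}.
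$$
For $q=\infty$, $e_k$ is the maximum over $i$. Thus $e_k$ measures how much the effect of $\varepsilon_i$ depends on the variables at the $k$th scale around $i$.

**Theorem 2.** *Let $q\in(2,\infty]$ and $\operatorname{Var}F_j=1$ for every $j$. Suppose that*
$$
\sum_{k=0}^{k_*}m_k^{1/2-1/q}\,e_k\le\delta\le e^{-1},\qquad \max_j\sum_iE(D_iF_j)^2\le\kappa^2 .
$$
*Then*
$$
\rho(F)\le C\,\kappa\,\delta\,\log^{3/2}(p/\delta)\,\log(1/\delta).
$$

Section 7 applies Theorem 1 to confidence surfaces.

We do not claim that the last logarithmic factor is necessary, or that $B_q<\infty$ is the weakest possible decay condition. The theorems concern the Gaussian law with the true covariance. Estimating that covariance is a separate source of error, which we do not study.

### 1.3 Method

We reveal each innovation with probability $t$, integrate out the others, and replace the missing covariance by Gaussian noise. The error of this interpolation is controlled by one matrix field $Q$ attached to a smoothed orthant (Section 2). Its trace is small regardless of the rank of the covariance (Section 3).

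The main difficulty is that $Q$ is evaluated at a random point that depends on the increments it measures. We show that the cost of removing this dependence is a small multiple of the quantity being estimated, so it can be absorbed (Lemma 6). No blocks are formed and no observations are discarded.

Several ingredients have precedents.

- The normal-cone argument is due to Nazarov [N]. Its codimension-two form appears in [FKLZ].
- Rank-free matrix estimates for independent sums appear in [GZ, CCKK26]. The latter also uses logistic weights and boundary layers.
- Random replacement of independent summands is used in [DZ, CCKK22, AL].
- The score representation in Lemma 6 is adapted from Ivanisvili, van Handel and Volberg [IHV].
- Lemma 3 proves a self-concordance property in the sense of Bach [B].
- The threshold averaging in Section 5 follows the mixed smoothing of [CCKo].

We use two classical results. *Prékopa's theorem* [P] implies that $x\mapsto Eg(x+Y)$ is log-concave when $g$ is log-concave and $Y$ is Gaussian. *Nazarov's inequality* [N, CCK17] states that a centered Gaussian vector $Y\in\mathbb R^p$ with all variances at least $\sigma^2$ satisfies
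$$
P(Y\le y+a\mathbf 1)-P(Y\le y)\le \frac a\sigma\big(\sqrt{2\log p}+2\big),\qquad y\in\mathbb R^p,\ a>0. \tag{1}
$$

## 2. Smoothed orthants

Fix $\beta>0$ and $Y\sim N(0,V)$ in $\mathbb R^p$, where $V$ may be singular. For $x=(x_0,\dots,x_p)$, define the log-concave functions
$$
\pi_k(x)=\frac{e^{\beta x_k}}{\sum_{l=0}^pe^{\beta x_l}},\qquad 0\le k\le p .
$$
We identify $\mathbb R^p$ with $\{x_0=0\}$. For a smooth positive log-concave function $f$, write
$$
\mu=\nabla\log f,\qquad M=-\nabla^2\log f\succeq0,\qquad
Q^f=f(\mu\mu^\top+M)=\frac{2\,\nabla f\,\nabla f^\top}{f}-\nabla^2f .
$$
Since $\nabla^2f=f(\mu\mu^\top-M)$, Cauchy–Schwarz gives
$$
(\partial_af)^2\le f\,Q^f[a],\qquad |\nabla^2f[a,b]|^2\le Q^f[a]\,Q^f[b]. \tag{2}
$$

**Lemma 3.** *Let $\nu\in\{2,3\}$, $\Pi=\pi_{k_1}\cdots\pi_{k_\nu}$, and $f(x)=E\,\Pi(x+Y)$ for $x\in\mathbb R^{p+1}$. Put $w_k(x)=E(\Pi\pi_k)(x+Y)/f(x)$. For all vectors $a,c,u$:*

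1. *$|\mu\cdot c|\le6\beta|c|$ and $Q^f[c]\le C\beta^2f|c|^2$;*
2. *$\sum_k(\partial_aw_k)^2/w_k\le M[a]/2$;*
3. *$Q^f(x+u)\preceq e^{C\beta|u|}Q^f(x)$.*

*Proof.* By Prékopa's theorem, $f$ and every $fw_k$ are log-concave. Also $\sum_kw_k=1$. From $\partial_c\log\pi_k=\beta(c_k-\sum_l\pi_lc_l)$ we get
$$
\mu\cdot c=\beta\Big(\sum_{r\le\nu}c_{k_r}-\nu\sum_kw_kc_k\Big),\qquad M[a,c]=\nu\beta\sum_kc_k\,\partial_aw_k . \tag{3}
$$
Let $E^*$ denote expectation under the law of $Y$ tilted by $\Pi(x+Y)$. Then
$$
M[c]=E^*[-\partial_c^2\log\Pi]-\operatorname{Var}^*(\partial_c\log\Pi)\le\nu\beta^2\sum_kw_kc_k^2 . \tag{4}
$$
Part 1 follows from (3) and (4).

Let $J$ be the sum in part 2, and take $c_k=\partial_aw_k/w_k$. By (3) and (4),
$$
\nu\beta J=M[a,c]\le\big(M[a]\,\nu\beta^2J\big)^{1/2}.
$$
Hence $J\le M[a]/\nu$, which proves part 2.

Log-concavity of $fw_k$ gives $\partial_a^2\log w_k\le M[a]$, that is,
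$$
\partial_a^2w_k\le w_kM[a]+(\partial_aw_k)^2/w_k .
$$
The left sides sum to zero and the right sides are nonnegative. Therefore $\sum_k|\partial_a^2w_k|\le2(M[a]+J)\le3M[a]$. By (3) and the symmetry of third derivatives,
$$
|\partial_cM[a]|=\nu\beta\Big|\sum_kc_k\,\partial_a^2w_k\Big|\le9\beta|c|\,M[a].
$$
Together with (4), this bounds
$$
\partial_cQ^f[a]=(\mu\cdot c)\,Q^f[a]+f\big(\partial_cM[a]-2(\mu\cdot a)M[a,c]\big)
$$
by $C\beta|c|Q^f[a]$ in absolute value. Gronwall's inequality gives part 3. ∎

From now on all vectors and derivatives are in $\mathbb R^p$, with the convention $c_0=0$. Define
$$
h(x)=E\pi_0(x+Y),\qquad f_j(x)=-\partial_jh(x)=\beta E(\pi_0\pi_j)(x+Y),
$$
$$
Q_x=\sum_{j=1}^pQ^{f_j}(x),\qquad \omega=\sup_x\sum_{j=1}^pf_j(x)\le\beta .
$$
Lemma 3 and (2) give
$$
Q_x[c]\le C\beta^2\omega|c|^2,\qquad |\nabla^3h(x)[c,a,a]|\le|c|\,Q_x[a],\qquad Q_{x+u}\preceq CQ_x\ \text{ if }\beta|u|\le1 . \tag{5}
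$$

The next lemma shows that $Q$ controls the increments of both $\nabla^2h$ and $Q$ itself, and does so in a Euclidean norm. For $W\succeq0$, write $|g|_W=\sup\{g\cdot b:W[b]\le1\}$. This is a Euclidean norm on the range of $W$, and is infinite elsewhere.

**Lemma 4.** *Let $A_x$ be either $Q_x$ or $\beta\nabla^2h(x)$. Then $A_x=\mathcal TG(x)$, where $G$ takes values in a finite-dimensional space and $\mathcal T$ is a fixed linear map into bilinear forms. For each $x$ there is a norm $\|\cdot\|_x$, Euclidean on the subspace where it is finite, such that*
$$
|(\mathcal Tg)[c,b]|\le C\beta|c|\,\|g\|_x\,Q_x[b]^{1/2}\quad\text{whenever }\|g\|_x<\infty, \tag{6}
$$
$$
\|G(x)\|_x^2\le C\omega,\qquad \|G(x+u)-G(x)\|_x^2\le CQ_x[u]\ \text{ if }\beta|u|\le1 . \tag{7}
$$

*Proof.* For $1\le j\le p$ and $0\le k\le p$, put
$$
f_{jk}=\beta E(\pi_0\pi_j\pi_k)(x+Y),\qquad w_{jk}=f_{jk}/f_j,\qquad W_{jk}=Q^{f_{jk}}+w_{jk}Q^{f_j}.
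$$
Let $\mu_j,M_j$ be the quantities attached to $f_j$. We have $\sum_kf_{jk}=f_j$ and $\partial_a\log f_{jk}=\mu_j\cdot a+\partial_aw_{jk}/w_{jk}$. Since $\sum_k\partial_aw_{jk}=0$, Lemma 3(2) gives
$$
\sum_kQ^{f_{jk}}[a]=Q^{f_j}[a]+2f_j\sum_k\frac{(\partial_aw_{jk})^2}{w_{jk}}\le2Q^{f_j}[a].
$$
Applying also parts 1 and 3 of Lemma 3 to $f_j$ and $f_{jk}$, we obtain
$$
\sum_{j,k}W_{jk}(x)\preceq3Q_x,\qquad W_{jk}(x+u)\preceq CW_{jk}(x)\ \text{ if }\beta|u|\le1 . \tag{8}
$$
For an array $g=(g_{jk})$ of vectors, set $\|g\|_x^2=\sum_{j,k}|g_{jk}|_{W_{jk}(x)}^2$.

If $A=\beta\nabla^2h$, take
$$
G_{jk}=\nabla f_{jk},\qquad (\mathcal Tg)[c,b]=-\beta\sum_{j,k}c_j\,g_{jk}\cdot b .
$$
If $A=Q$, take
$$
G_{jk}=2f_{jk}\mu_j-\nabla f_{jk},\qquad (\mathcal Tg)[c,b]=\beta\sum_{j,k}(c_j-2c_k)\,g_{jk}\cdot b .
$$
In the second case $A=\mathcal TG$ because $Q^{f_j}[c,b]=2(\partial_cf_j)(\mu_j\cdot b)-\partial_b\partial_cf_j$ and, by (3), $\partial_cf_j=\beta\sum_k(c_j-2c_k)f_{jk}$.

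In both cases (6) follows from Cauchy–Schwarz and (8). Next, (2) and the identity
$$
\partial_a(f_{jk}\,\mu_j\cdot b)=(\partial_af_{jk})(\mu_j\cdot b)-f_{jk}M_j[a,b]
$$
give
$$
(G_{jk}\cdot b)^2\le Cf_{jk}W_{jk}[b],\qquad (\partial_aG_{jk}\cdot b)^2\le CW_{jk}[a]\,W_{jk}[b].
$$
The first inequality gives the first part of (7). For the second part, integrate the second inequality's square root along $[x,x+u]$. By (8), this yields $|G_{jk}(x+u)-G_{jk}(x)|^2_{W_{jk}(x)}\le CW_{jk}(x)[u]$. Now sum over $j,k$. ∎

## 3. A trace bound without eigenvalues

**Lemma 5.** *Suppose that $0<\sigma_-^2\le V_{jj}\le\sigma_+^2$ for all $j$. For every $\lambda\ge2$ and every $x$,*
$$
\langle Q_x,V\rangle\le\frac C{\sigma_-}\Big\{\lambda^3\Big[h\Big(x-\frac{\sigma_+}{\lambda}\mathbf 1\Big)-h(x)\Big]+p^2\lambda^2e^{-\lambda^2/2}\Big\}.
$$

*Proof.* **Reduction to a Gaussian distribution function.** By continuity we may assume $V\succ0$. Let $\Psi(y)=P(Y\le y)$, $\psi_j=\partial_j\Psi$ and $\psi_{jk}=\partial_j\partial_k\Psi$. Each $\psi_j$ is positive and, by Prékopa's theorem, log-concave.

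Let $g_0,\dots,g_p$ be independent standard Gumbel variables, and put $U_j=(g_j-g_0)/\beta$. Then $\pi_0(x)=P(x+U\le0)$. Thus
$$
h(x)=E\Psi(-x-U),\qquad f_j(x)=E\psi_j(-x-U).
$$
Cauchy–Schwarz, applied to the term $\nabla f\nabla f^\top/f$, gives $Q^{f_j}(x)\preceq E\,Q^{\psi_j}(-x-U)$.

Standardizing the coordinates multiplies the nonnegative number $\langle Q^{\psi_j},V\rangle$ by $V_{jj}^{1/2}\geq\sigma_-$. A shift of $1/\lambda$ in standardized coordinates is a shift of at most $\sigma_+/\lambda$ in the original ones. It therefore suffices to prove, when $V$ has unit diagonal, that
$$
\sum_j\langle Q^{\psi_j}(y),V\rangle\le C\big(\lambda^3\Delta+p^2\lambda^2e^{-\lambda^2/2}\big),\qquad \Delta=\Psi(y+\mathbf 1/\lambda)-\Psi(y). \tag{9}
$$

**Faces.** Write $Y_j=a_j\cdot z$, where $z$ is standard Gaussian and the $a_j$ are linearly independent unit vectors. Let $\mathcal P=\{z:a_j\cdot z\le y_j\text{ for all }j\}$. Let $P_j$ be the conditional probability of the other constraints given $Y_j=y_j$. Define $P_{jk}$ in the same way, given $Y_j=y_j$ and $Y_k=y_k$.

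For $j\ne k$, let $z_{jk}\in\operatorname{span}(a_j,a_k)$ solve $a_j\cdot z_{jk}=y_j$ and $a_k\cdot z_{jk}=y_k$. Let $\vartheta_{jk}=\arccos V_{jk}$. With $\phi_d$ the standard Gaussian density in dimension $d$,
$$
\psi_j=\phi_1(y_j)P_j,\qquad \psi_{jk}=\frac{\phi_2(z_{jk})P_{jk}}{(1-V_{jk}^2)^{1/2}} .
$$

To the relative interior of each proper face of $\mathcal P$, add the nonzero vectors of its outer normal cone of length at most $1/\lambda$. The resulting sets are disjoint, because the nearest point in $\mathcal P$ is unique. They lie in the layer whose Gaussian measure is $\Delta$.

If $|y_j|\le\lambda$, the set attached to facet $j$ has measure at least $e^{-3/2}\psi_j/\lambda$. If $|z_{jk}|_2\le\lambda$, the set attached to the face $jk$ has measure at least $e^{-3/2}\phi_2(z_{jk})P_{jk}\vartheta_{jk}/(2\lambda^2)$. Bounding the remaining terms by Gaussian densities gives
$$
\sum_j\psi_j\le C\lambda\Delta+pe^{-\lambda^2/2},\qquad
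\sum_{j<k}|z_{jk}|_2\,\vartheta_{jk}\,\phi_2(z_{jk})P_{jk}\le C\lambda^3\Delta+p^2\lambda e^{-\lambda^2/2}. \tag{10}
$$

**The gradient term of $Q^{\psi_j}$.** The number $\psi_j$ is the integral of $\phi_p$ over facet $j$. Differentiating under translations of $\mathcal P$ gives $V[\nabla\psi_j]=\psi_j^2|\bar z_j|_2^2$, where $\bar z_j$ is the Gaussian barycenter of that facet.

Write $\bar z_j=y_ja_j+v$, where $v$ is the barycenter of a subset of $a_j^\perp$ of Gaussian measure $P_j$. Jensen's inequality for $e^{v\cdot z}$ gives $e^{|v|_2^2}\le e^{|v|_2^2/2}/P_j$. Hence $|\bar z_j|_2^2\le y_j^2+2\log(1/P_j)\le2\log(1/\psi_j)$, and
$$
\frac{V[\nabla\psi_j]}{\psi_j}\le2\psi_j\log\frac1{\psi_j}\le\lambda^2\psi_j+\lambda^2e^{-\lambda^2/2}. \tag{11}
$$

**The Hessian term.** Moving $y$ along the $j$th column of $V$ leaves $P_j$ unchanged. Therefore $\sum_kV_{jk}\psi_{jk}=-y_j\psi_j$. Summing over $j$ gives $-\langle\nabla^2\Psi,V\rangle=\sum_jy_j\psi_j$. Differentiate this in the direction $\mathbf 1$, and use the preceding identity to eliminate $\psi_{jj}$:
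$$
-\sum_j\langle\nabla^2\psi_j,V\rangle=\sum_j(1-y_j^2)\psi_j+\sum_{j<k}(y_j+y_k)(1-V_{jk})\psi_{jk}. \tag{12}
$$
We have $y_j+y_k=(a_j+a_k)\cdot z_{jk}\le\sqrt{2(1+V_{jk})}\,|z_{jk}|_2$ and $\sqrt{2(1-V_{jk})}\le\vartheta_{jk}$. Thus
$$
(y_j+y_k)(1-V_{jk})\psi_{jk}\le|z_{jk}|_2\,\vartheta_{jk}\,\phi_2(z_{jk})P_{jk}.
$$
Combining this with (10)–(12) proves (9). ∎

## 4. Interpolation and decoupling

We now work under the assumptions of Theorem 2. The formulas are written for $q<\infty$. For $q=\infty$, the events of large increments below are null and the same conclusions hold.

### 4.1 Revealing the innovations

Fix $t\in[0,1]$ and put $s=1-t$. Independently for each $i$, let $\eta_i=\varepsilon_i$ with probability $t$, and let $\eta_i=*$ otherwise. For an integrable function $U(\varepsilon)$, let $U(\eta)$ denote $U$ with the starred coordinates integrated out. Let $\eta^{i\to x}$ denote $\eta$ with coordinate $i$ set to $x$.

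Take an independent copy $\tilde\varepsilon$ of $\varepsilon$, and define
$$
\xi_{i,k}(\eta)=D_{i,k}(\eta^{i\to\tilde\varepsilon_i}),\qquad \Gamma_k(\eta)=\sum_i\xi_{i,k}(\eta)\,\xi_{i,k}(\eta)^\top .
$$
We omit $k$ when $k=k_*$. Then
$$
\xi_i=F(\eta^{i\to\tilde\varepsilon_i})-F(\eta^{i\to*}),\qquad E[\xi_i\mid\eta]=0 .
$$
Put $\gamma_t=E\,\Gamma(\eta)$. Integrating out coordinates is a conditional expectation, so the inequalities of Jensen and Minkowski give
$$
\sum_iE|\xi_{i,k}-\xi_{i,k-1}|^q\le e_k^q,\qquad \sum_iE|\xi_i|^q\le\delta^q,\qquad E\,\Gamma_k(\eta)\preceq\gamma_t . \tag{13}
$$
Couple the revealed sets so that they increase with $t$. Jensen's inequality then shows that $\gamma_t$ is nondecreasing in the positive semidefinite order. Also $(\gamma_1)_{jj}\le\kappa^2$.

Differentiating the product law of $\eta$ gives, for every integrable function $\Phi$,
$$
\frac d{dt}E\,\Phi(\eta)=\sum_iE\big[\Phi(\eta^{i\to\tilde\varepsilon_i})-\Phi(\eta^{i\to*})\big]. \tag{14}
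$$
In particular, $\frac d{dt}\operatorname{Cov}F(\eta)=\gamma_t$. The missing covariance is therefore
$$
V_t=\operatorname{Cov}F-\operatorname{Cov}F(\eta)=\int_t^1\gamma_u\,du .
$$
Monotonicity of $\gamma$ gives $s\gamma_t\preceq V_t$ and $sV_0\preceq V_t\preceq s\gamma_1$. Hence
$$
s\gamma_t\preceq V_t,\qquad s\le(V_t)_{jj}\le\kappa^2s . \tag{15}
$$
In particular, $\kappa\ge1$.

Let $h=h_t$, $Q$ and $\omega$ be the objects of Section 2 for $V=V_t$. For a threshold $y\in\mathbb R^p$, put
$$
X=F(\eta)-y,\qquad H_t(y)=E\,h_t(X).
$$
Then $H_0(y)=E\pi_0(Z-y)$ with $Z\sim N(0,\operatorname{Cov}F)$, and $H_1(y)=E\pi_0(F-y)$.

### 4.2 Decoupling

Let $\eta'$ be an independent copy of $\eta$, and let $\alpha_l$ be independent Bernoulli$(r)$ variables, independent of everything else. Set $\zeta_l=\eta_l$ if $\alpha_l=1$, and $\zeta_l=\eta_l'$ otherwise. Thus $\zeta$ has the law of $\eta$. It equals $\eta$ when $r=1$ and is independent of $\eta$ when $r=0$. For a matrix field $A$, define
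$$
\Phi_k^A(r)=E\langle A_X,\Gamma_k(\zeta)\rangle,\qquad
\mathcal E=\max_k\sup_{0\le r\le1}\Phi_k^Q(r),\qquad
\mathcal E_0=\langle EQ_X,\gamma_t\rangle .
$$
By (5), $\mathcal E$ is finite. By (13), $\Phi_k^Q(0)\le\mathcal E_0$.

**Lemma 6.** *There is an absolute constant $C_1\geq1$ such that, if $\beta\delta\le1/2$, then for $A\in\{Q,\beta\nabla^2h\}$ and all $k,r$,*
$$
|\Phi_k^A(r)-\Phi_k^A(0)|\le C_1\beta\delta\,(\mathcal E+\omega).
$$

*Proof.* Put $\delta_k=m_k^{1/2-1/q}e_k$ and $\Phi^A_{-1}=0$. Since $\sum_k\delta_k\le\delta$, it suffices to show that the oscillation of $\Phi_k^A-\Phi_{k-1}^A$ on $[0,1]$ is at most $C\beta\delta_k(\mathcal E+\omega)$. We may assume $e_k>0$. Write
$$
c_i=\xi_{i,k}(\zeta)-\xi_{i,k-1}(\zeta),\qquad b_i=\xi_{i,k}(\zeta)+\xi_{i,k-1}(\zeta).
$$
Since $A_X$ is symmetric,
$$
\Phi_k^A(r)-\Phi_{k-1}^A(r)=\sum_iE\,A_X[c_i,b_i],\qquad \sum_iE\,Q_X[b_i]\le4\mathcal E .
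$$
Split each term according to whether $|c_i|$ exceeds $\tau=e_km_k^{-1/q}$. Note that $\tau\sqrt{m_k}=\delta_k$.

**Step 1: large $c_i$.** By (13),
$$
\sum_iE|c_i|^21_{\{|c_i|>\tau\}}\le\tau^{2-q}e_k^q=\delta_k^2 .
$$
Lemma 4 gives $|A_X[c,b]|\le C\beta|c|(\omega Q_X[b])^{1/2}$. By Cauchy–Schwarz, the large terms contribute at most $C\beta\delta_k\sqrt{\omega\mathcal E}$ for every $r$.

**Step 2: a formula for the derivative.** Put $T_i(\zeta)=c_ib_i^\top1_{\{|c_i|\le\tau\}}$. It depends on $\zeta$ only through the coordinates in $N_k(i)$. For $0<r<1$, let $\chi_l=(\alpha_l-r)/(r(1-r))$. Differentiating the law of $\alpha$ gives
$$
\frac d{dr}E\langle A_X,T_i(\zeta)\rangle=\sum_{l\in N_k(i)}E\big[\chi_l\langle A_X,T_i(\zeta)\rangle\big]. \tag{16}
$$
Define
$$
X^l=F(\eta^{l\to\eta_l'})-y,\qquad u_l=X^l-X,\qquad J_l=1_{\{\beta|u_l|\le1\}} .
$$
Averaging $\chi_lT_i(\zeta)$ over $\alpha_l$ gives $T_i(\zeta^{l\to\eta_l})-T_i(\zeta^{l\to\eta_l'})$. This changes sign when $\eta_l$ and $\eta_l'$ are exchanged. The matrix $\frac12J_l(A_X+A_{X^l})$ is invariant under that exchange and does not involve $\alpha$. We may therefore subtract it from $A_X$ in the $l$th term of (16).

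In the notation of Lemma 4, the right side of (16) becomes
$$
E\Big\langle\mathcal T\sum_{l\in N_k(i)}\chi_lg_l,\ T_i(\zeta)\Big\rangle,\qquad
g_l=\tfrac12J_l\big(G(X)-G(X^l)\big)+(1-J_l)\,G(X). \tag{17}
$$

**Step 3: the size of the $g_l$.** We claim that
$$
\sum_lE\|g_l\|_X^2\le C(\mathcal E+\omega). \tag{18}
$$
By (7), $\|g_l\|_X^2\le CJ_lQ_X[u_l]+C\omega(1-J_l)$. Write $u_l=v_l'-v_l$, where
$$
v_l=F(\eta)-F(\eta^{l\to*}),\qquad v_l'=F(\eta^{l\to\eta_l'})-F(\eta^{l\to*}).
$$
Given $\eta$, the vector $v_l'$ has the law of $\xi_l(\eta)$ with probability $t$ and is zero otherwise. Moreover, $(X^l,v_l)$ has the same law as $(X,v_l')$. By (13) and Markov's inequality,
$$
\sum_lP(J_l=0)\le(2\beta\delta)^q\le1 .
$$
By (5), $J_lQ_X[u_l]\le2Q_X[v_l']+CQ_{X^l}[v_l]$. Consequently,
$$
\sum_lE\,J_lQ_X[u_l]\le C\sum_lE\,Q_X[\xi_l(\eta)]\le C\mathcal E .
$$
This proves (18).

**Step 4: small $c_i$.** The $\chi_l$ are independent and centered, with variance $1/(r(1-r))$. They are independent of $X$ and of all the $g_l$. Since $\|\cdot\|_X$ is Euclidean on the span of the $g_l$,
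$$
\sum_iE\Big\|\sum_{l\in N_k(i)}\chi_lg_l\Big\|_X^2
=\sum_i\sum_{l\in N_k(i)}\frac{E\|g_l\|_X^2}{r(1-r)}
\le\frac{Cm_k(\mathcal E+\omega)}{r(1-r)} .
$$
Apply (6) to (17), and then Cauchy–Schwarz. This gives
$$
\Big|\frac d{dr}\sum_iE\langle A_X,T_i(\zeta)\rangle\Big|
\le C\beta\tau\Big(\frac{m_k(\mathcal E+\omega)}{r(1-r)}\Big)^{1/2}\mathcal E^{1/2}
\le\frac{C\beta\delta_k(\mathcal E+\omega)}{\sqrt{r(1-r)}} .
$$
Integrating over $r$ and adding Step 1 completes the proof. ∎

From now on, fix $\beta=1/(2C_1\delta)$. Lemma 6 with $A=Q$ gives $\mathcal E\le\mathcal E_0+\frac12(\mathcal E+\omega)$. Since $\mathcal E$ is finite,
$$
\mathcal E\le2\mathcal E_0+\omega . \tag{19}
$$

### 4.3 The derivative of the interpolation

**Lemma 7.** *For $0<t<1$, we have $|\partial_tH_t(y)|\le C\delta\,(\mathcal E_0+\omega)$.*

*Proof.* Put $X_{(i)}=F(\eta^{i\to*})-y=X-v_i$. The heat equation gives $\partial_th_t=-\frac12\langle\nabla^2h_t,\gamma_t\rangle$. By (14),
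$$
\partial_tH_t(y)=\sum_iE\big[h(X_{(i)}+\xi_i)-h(X_{(i)})\big]-\tfrac12E\langle\nabla^2h(X),\gamma_t\rangle .
$$
The first-order Taylor terms have mean zero, so
$$
\partial_tH_t(y)=\tfrac12E\langle\nabla^2h(X),\Gamma(\eta)-\gamma_t\rangle+\sum_iER_i ,
$$
where
$$
R_i=\int_0^1(1-u)\big(\nabla^2h(X-v_i+u\xi_i)-\nabla^2h(X)\big)[\xi_i]\,du .
$$
The first term equals $(\Phi^A_{k_*}(1)-\Phi^A_{k_*}(0))/(2\beta)$ with $A=\beta\nabla^2h$. By Lemma 6, its absolute value is at most $C\delta(\mathcal E+\omega)$.

Let $d_i=|\xi_i|+|v_i|$, so that $\sum_iEd_i^q\le(2\delta)^q$. If $\beta d_i\le1$, then (5) gives $|R_i|\le C\beta^{-1}Q_X[\xi_i]$. These terms contribute at most $C\mathcal E/\beta$.

In all cases, Lemma 4 and (5) give $|R_i|\le C\beta\omega|\xi_i|^2$. Also
$$
\sum_iE\,d_i^2\,1_{\{\beta d_i>1\}}\le\beta^{q-2}(2\delta)^q\le\beta^{-2}.
$$
The remaining terms therefore contribute at most $C\omega/\beta$. Now use $\beta^{-1}=2C_1\delta$ and (19). ∎

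## 5. Proof of Theorem 2

Replacing $F$ by $(F,-F)$ doubles $p$ and changes neither $\delta$ nor $\kappa$. It therefore suffices to treat orthants $\{x\le y\}$; open and infinite endpoints follow by monotone limits. We may assume $\kappa\delta\le1$, since otherwise the bound is trivial. Put
$$
L=\log(p/\delta)\ge1,\qquad \varrho=\sup_{t,y}|H_t(y)-H_0(y)|\le1 .
$$
The Gumbel representation in Section 3 writes $h_t$ as a mixture of Gaussian distribution functions. By (1) and (15),
$$
\omega\le C\sqrt{L/s},\qquad 0\le H_0(y+a\mathbf 1)-H_0(y)\le Ca\sqrt L\quad(a>0). \tag{20}
$$

**Times with $s<\delta^6$.** A Gaussian vector with covariance $\gamma_t$ has expected squared maximum norm at most $C\kappa^2L$. By (5),
$$
\mathcal E_0\le C\beta^2\omega\kappa^2L\le C\delta^{-2}\kappa^2L^{3/2}s^{-1/2}.
$$
The integral over $0<s<\delta^6$ is at most $C\delta\kappa^2L^{3/2}\le C\kappa L^{3/2}$.

**Times with $s\ge\delta^6$.** Take $\lambda=\sqrt{8L}$ and $a=\kappa\sqrt s/\lambda$. Then $p^2\lambda^2e^{-\lambda^2/2}\le8\delta^3\le8\sqrt s$. By (15) and Lemma 5,
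$$
\mathcal E_0\le\frac1sE\langle Q_X,V_t\rangle\le\frac{C\lambda^3}{s^{3/2}}\big[H_t(y+a\mathbf 1)-H_t(y)\big]+\frac Cs . \tag{21}
$$
We average over thresholds $y+u\mathbf 1$ with $u\in[0,\ell]$, where $\ell>0$ is chosen below. By (20),
$$
\begin{aligned}
&\frac1\ell\int_0^\ell\big[H_t(y+(u+a)\mathbf 1)-H_t(y+u\mathbf 1)\big]du\\
&\qquad=\frac1\ell\int_0^a\big[H_t(y+(u+\ell)\mathbf 1)-H_t(y+u\mathbf 1)\big]du
\le Ca\Big(\sqrt L+\frac\varrho\ell\Big).
\end{aligned}
$$
The average of (21) is thus at most $C\kappa Ls^{-1}(\sqrt L+\varrho/\ell)$.

**Closing the estimate.** Integrate Lemma 7 over time, using these two ranges and (20). For all $t$ and $y$,
$$
\Big|\frac1\ell\int_0^\ell(H_t-H_0)(y+u\mathbf 1)\,du\Big|\le C_2\,\kappa\delta L\log(1/\delta)\Big(\sqrt L+\frac\varrho\ell\Big).
$$
Choose $\ell=2C_2\kappa\delta L\log(1/\delta)$. The right side becomes $(\ell\sqrt L+\varrho)/2$.

The function $H_t$ is nondecreasing, so $H_t(y)$ lies between its averages over $u\in[-\ell,0]$ and $u\in[0,\ell]$. With (20), this gives $\varrho\le C\ell\sqrt L+\varrho/2$. Hence
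$$
\varrho\le C\kappa\delta L^{3/2}\log(1/\delta).
$$

**Removing the smoothing.** Let $a_0=L/\beta$. Since $pe^{-\beta a_0}=\delta$,
$$
1_{\{x\le-a_0\mathbf 1\}}-\delta\le\pi_0(x)\le1_{\{x\le a_0\mathbf 1\}}+\delta .
$$
Together with (1), this yields
$$
|P(F\le y)-P(Z\le y)|\le\varrho+2\delta+Ca_0\sqrt L\le C\kappa\delta L^{3/2}\log(1/\delta).\qquad∎
$$

## 6. Time series

### 6.1 Proof of the first bound in Theorem 1

Replacing $X_t$ by $E[X_t\mid\varepsilon_i,\ i\ge-N]$ does not increase the dependence coefficients. As $N\to\infty$, the resulting sums converge to $S_n$ in $L^2$. The limiting Gaussian law gives no mass to boundaries of rectangles, so a uniform bound on $\rho$ passes to the limit. We may therefore assume that there are finitely many innovations.

Write $\theta=\theta_q$ and $\Theta(m)=\sum_{k\ge m}\theta(k)$. We have $D_iX_t=0$ for $t<i$, and $\|D_iX_t\|_q\le\theta(t-i)$ for $t\geq i$.

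Let $E_{i,m}$ denote conditional expectation given the $\varepsilon_l$ with $|l-i|<m$. We claim that, for $t\ge i$ and $m\geq1$,
$$
\|D_iX_t-E_{i,m}D_iX_t\|_q\le2\min\{\theta(t-i),\Theta(m)\}. \tag{22}
$$
The bound $2\theta(t-i)$ is immediate, and it suffices when $t-i\ge m$. When $t-i<m$, the operator $E_{i,m}$ acts on $X_t$ by integrating out the innovations with $l\le i-m$. Doing this one innovation at a time gives $\|X_t-E_{i,m}X_t\|_q\le\Theta(m)$. Since $D_i$ commutes with $E_{i,m}$ and has norm at most $2$, (22) follows.

Put $\Lambda(m)=\sum_{k\ge0}\min\{\theta(k),\Theta(m)\}$. Young's convolution inequality and (22) give
$$
\Big(\sum_i\|D_iS_n-E_{i,m}D_iS_n\|_q^q\Big)^{1/q}\le2n^{1/q-1/2}\Lambda(m).
$$
Take $F_j=S_{nj}/\sqrt{\operatorname{Var}S_{nj}}$ and $N_k(i)=\{l:|l-i|<2^k\}$. Then $m_k\le2^{k+1}$, and
$$
e_0\le\sigma^{-1}n^{1/q-1/2}\,\Theta(0),\qquad e_k\le2\sigma^{-1}n^{1/q-1/2}\,\Lambda(2^{k-1})\quad(k\ge1).
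$$
For every integer $r\ge1$, we have $\Lambda(m)\le r\Theta(m)+\Theta(r)$. Taking $m=2^k$ and $r=2^{\lfloor k/2\rfloor}$ gives
$$
\sum_{k\ge0}2^{k/2}\Lambda(2^k)\le C\sum_{k\ge0}2^k\Theta(2^k)\le CB_q .
$$
We may therefore take $\delta=C\sigma^{-1}B_q\,n^{1/q-1/2}$, with $C\ge1$.

Next, $D_iS_{nj}=n^{-1/2}\sum_{k\ge0}D_iX_{i+k,j}$, where terms with $i+k\notin\{1,\dots,n\}$ are omitted. Minkowski's inequality gives $\sum_iE(D_iS_{nj})^2\le\bar B^2$. So we may take $\kappa=\bar B/\sigma$.

The Efron–Stein inequality gives $\kappa\ge1$. Hence $B_q\ge\sigma$ and $\delta\ge n^{-1/2}$. If $\delta>1/e$, the claimed bound is trivial. Otherwise it follows from Theorem 2. ∎

*Remark.* For finite $q$, the proof allows slower decay. If $\Theta(m)=O(m^{-a})$, taking $r=\lceil m^{a/(1+a)}\rceil$ gives $\Lambda(m)=O(m^{-a^2/(1+a)})$. The same rate therefore holds whenever $a^2/(1+a)>1/2-1/q$.

### 6.2 Proof of the second bound

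Let $U=X_{tj}-X_{tj}^{(t-k)}$. The exponential moment bound gives $\|U\|_{2q}\le CKq$. By Hölder's inequality,
$$
\|U\|_q\le\|U\|_2^{1/(q-1)}\,\|U\|_{2q}^{1-1/(q-1)}\le CKq\,\chi^{k/q}. \tag{23}
$$
Take $q=\max\{3,\log(pn)\}$, so that $p^{1/q}n^{1/q}\le e$. Then $\theta_q(k)\le CKq\chi^{k/q}$. It follows that $B_q\le C_\chi Kq^3$. Also $\bar B\le C_\chi K$. Now apply the first bound. ∎

### 6.3 The exponent is optimal

Sharp lower bounds for independent observations are given in [CCKK26]. We include a simple example with $p=2$.

Fix $2<q<\infty$. Let $X_t=(g_t,\,g_t+Y_t)$, where all the $g_t$ and $Y_t$ are independent and $g_t\sim N(0,1)$. Let $Y_t$ equal each of $\pm n^{1/q}$ with probability $1/(8n)$, and equal zero otherwise. Then $B_q\le C_q$, and we may take $\sigma=1$.

The symmetric variable $T=n^{-1/2}\sum_tY_t$ has standard deviation $v=\frac12n^{1/q-1/2}$. It satisfies $E|T|\le v/2$ and $E|T|^3\le Cv^3$. Expanding the normal distribution function at zero gives
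$$
P(S_n\le0)=P\big(g_1\le-\max\{T,0\}\big)=\tfrac12-\tfrac12\phi_1(0)\,E|T|+O(v^3).
$$
For the Gaussian vector with the same covariance, the same formula holds with $E|T|$ replaced by $v\sqrt{2/\pi}$. Since $\sqrt{2/\pi}>1/2$, we get $\rho(S_n)\ge c\,n^{-1/2+1/q}$ for large $n$.

For $q=\infty$, sums of independent signs give the lower bound $cn^{-1/2}$.

## 7. Confidence surfaces for functional time series

Consider the model of [DW],
$$
X_i(v)=m(i/n,v)+e_i(v),\qquad v\in[0,1],\quad 1\le i\le n,
$$
where the centered curve $e_i$ is a function of $(\varepsilon_i,\varepsilon_{i-1},\dots)$. Let $\mathcal K$ be a Lipschitz kernel supported on $[-1,1]$ with $\int\mathcal K=1$. For a bandwidth $b=b_n<1/2$ with $nb\to\infty$, define
$$
\hat m(u,v)=\frac{\sum_i\mathcal K\big((i/n-u)/b\big)X_i(v)}{\sum_i\mathcal K\big((i/n-u)/b\big)},\qquad (u,v)\in\mathcal D=[b,1-b]\times[0,1].
$$
Put $W=\sqrt{nb}\,(\hat m-E\hat m)$ and $r_n=\sqrt{nb}\,\sup_{\mathcal D}|E\hat m-m|$. Assume, uniformly in all indices:

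1. $Ee^{|e_i(v)|/K}\le2$ and $\|e_i(v)-e_i^{(i-k)}(v)\|_2\le K\chi^k$, with $\chi\in(0,1)$;
2. $E\|e_i\|_{H^1}^2\le K^2$, where $H^1$ is the Sobolev space on $[0,1]$;
3. $\operatorname{Var}W(u,v)\ge\sigma^2>0$ on $\mathcal D$.

These correspond to the moment, dependence, smoothness and long-run variance assumptions of [DW]. Local stationarity is needed only as one way of verifying condition 3.

**Theorem 8.** *Let $\mathcal Z$ be the continuous centered Gaussian field with the covariance of $W$. For all large $n$,*
$$
\sup_x\Big|P\Big(\sqrt{nb}\,\sup_{\mathcal D}|\hat m-m|\le x\Big)-P\Big(\sup_{\mathcal D}|\mathcal Z|\le x\Big)\Big|
\le C\Big(\frac{\log^{11/2}n}{\sqrt{nb}}+r_n\sqrt{\log n}\Big),
$$
*where $C$ depends only on $K,\chi,\sigma$ and $\mathcal K$.*

*Proof.* Write $W(u,v)=\sum_iw_i(u)e_i(v)$. The denominator of $\hat m$ is $nb+O(1)$. Hence
$$
|w_i(u)|\le C(nb)^{-1/2},\qquad \sum_iw_i(u)^2\le C,\qquad |w_i(u)-w_i(u')|\le Cn|u-u'| .
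$$
By the Sobolev embedding,
$$
|W(u,v)-W(u',v')|\le C\big(n|u-u'|+|v-v'|^{1/2}\big)\sum_i\|e_i\|_{H^1}.
$$
Take a grid in $\mathcal D$ of mesh $n^{-6}$, with $p\le Cn^{12}$ points. By Markov's inequality, $\sup_{\mathcal D}|W|$ and the grid maximum differ by at most $1/n$, except with probability $C/n$. The same holds for $\mathcal Z$, which is obtained by replacing $(e_1,\dots,e_n)$ with a Gaussian element of $(H^1)^n$ having the same covariance.

Apply Theorem 1 to the vectors $\big(\sqrt n\,w_i(u)e_i(v)\big)_{(u,v)}$ indexed by the grid, with $q=\max\{3,\log(pn)\}$. By (23), $B_q\le Cb^{-1/2}\log^3n$. The bound on $\sum_iw_i(u)^2$ gives $\bar B\le C$. The error on the grid is therefore at most $C(nb)^{-1/2}\log^{11/2}n$.

Finally, bias and discretization shift the threshold by at most $r_n+2/n$. By (1), this costs at most $C(r_n+1/n)\sqrt{\log n}$. ∎

With the fourth-order kernel and smooth mean of [DW], one has $r_n=O(\sqrt{nb}\,(b^4+n^{-1}))$. The bandwidth $b\asymp n^{-1/5}$ then gives a total error of $O(n^{-2/5}\log^{11/2}n)$. The bound in [DW, Theorem 1] is no better than $n^{-4/37}$ for any bandwidth.

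## References

- [AL] P. M. Aronow and P. Lopatto. Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
- [B] F. Bach. Self-concordant analysis for logistic regression. *Electron. J. Stat.* 4 (2010).
- [BKR] H. Bong, A. K. Kuchibhotla and A. Rinaldo. Dual induction CLT for high-dimensional m-dependent data. arXiv:2306.14299.
- [CCK13] V. Chernozhukov, D. Chetverikov and K. Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* 41 (2013).
- [CCK17] V. Chernozhukov, D. Chetverikov and K. Kato. Detailed proof of Nazarov's inequality. arXiv:1711.10696.
- [CCKK22] V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50 (2022).
- [CCKK26] V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
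- [CCKo] V. Chernozhukov, D. Chetverikov and Y. Koike. Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33 (2023).
- [CCW] J. Chang, X. Chen and M. Wu. Central limit theorems for high dimensional dependent data. *Bernoulli* 30 (2024).
- [DW] H. Dette and W. Wu. Confidence surfaces for the mean of locally stationary functional time series. arXiv:2109.03641.
- [DZ] H. Deng and C.-H. Zhang. Beyond Gaussian approximation: bootstrap for maxima of sums of independent random vectors. *Ann. Statist.* 48 (2020).
- [FKLZ] X. Fang, Y. Koike, S.-H. Liu and Y.-K. Zhao. High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.
- [GZ] Gao and Zhang. Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.
- [IHV] P. Ivanisvili, R. van Handel and A. Volberg. Rademacher type and Enflo type coincide. *Ann. of Math.* 192 (2020).
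- [J16] M. Jirak. Berry–Esseen theorems under weak dependence. *Ann. Probab.* 44 (2016).
- [J20] M. Jirak. A Berry–Esseen bound with (almost) sharp dependence conditions. arXiv:2008.07332.
- [LM] M. E. Lopes and R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
- [N] F. Nazarov. On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1807 (2003).
- [P] A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973).
- [SS] Z.-Y. Su and X. Sun. Optimal high-dimensional martingale CLTs over rectangles. arXiv:2611.27929.
- [W] W. B. Wu. Nonlinear system theory: another look at dependence. *Proc. Natl. Acad. Sci. USA* 102 (2005).
- [ZC] X. Zhang and G. Cheng. Gaussian approximation for high dimensional vector under physical dependence. *Bernoulli* 24 (2018).
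- [ZW] D. Zhang and W. B. Wu. Gaussian approximation for high dimensional time series. *Ann. Statist.* 45 (2017).
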